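# The asymptotic structure of nearly mixed interchange processes

Claude

*Autonomous unpublished manuscript*

We study the interchange process on weighted graphs with a uniform spectral gap that are dense, or are expanders of polynomial degree. No symmetry is assumed. Under a condition on the smallest degrees, which every regular graph satisfies, we determine the likelihood ratio with respect to the uniform permutation. The limit experiment combines Poisson counts with a Gaussian shift. It follows that the process has cutoff, and that its distance to equilibrium is asymptotically that of independent random walkers. On regular graphs the limit profile changes from Poissonian to Gaussian when the gap falls below one half.

## 1. Introduction

The interchange process places a card on each vertex of a weighted graph and swaps the cards at the ends of each edge at a rate equal to its weight. On the complete graph this is the random transposition shuffle. Diaconis and Shahshahani (1981) proved that it has cutoff, Teyssier (2020) found its Poisson limit profile, and Jain and Sawhney (2024) approximated its entire law.

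On any graph, the spectral gap is that of a single walker (Caputo, Liggett and Richthammer (2010)). Oliveira (2013) conjectured that such particle systems mix, up to a constant factor, as fast as independent walkers. Bounds in this direction are due to Hermon and Pymar (2020), Alon and Kozma (2020) and Hermon and Salez (2021). Cutoff is known for particular graphs, including the star (Diaconis (1988), with the profile in Nestoridi (2024)), the path (Lacoin (2016)), dumbbells (Patkó and Pete (2019)) and the complete graph with two vertex weights (Nestoridi and Yan (2024)). These results rest on explicit diagonalization, symmetry or monotonicity. To our knowledge, cutoff and the limit profile have remained open for graphs without such structure, even for the random graph $G(n,1/2)$.

This paper settles both questions for all dense regular graphs with a uniform gap, for expanders with polynomially small nontrivial eigenvalues, for $G(n,p)$ with polynomial degrees, and for many irregular graphs. On these graphs Oliveira's comparison holds in its sharpest form: the two distances to equilibrium differ by $o(1)$, uniformly in time.

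Let $C=(c(x,y))$ be a symmetric non-negative $n\times n$ matrix with zero diagonal. The position of card $x$ at time $t$ is $\sigma_t(x)$, and $\sigma_0$ is the identity. The generator is $-\Delta$, where
$$\Delta f(\sigma)=\sum_{x<y}c(x,y)\{f(\sigma)-f((xy)\sigma)\}.$$
Let $U$ be the uniform law on $S_n$, let $f_t$ be the density of $\sigma_t$ with respect to $U$, and put $d(t)=\frac12\|f_t-1\|_{L^1(U)}$.

The degrees are $\gamma(x)=\sum_yc(x,y)$, with minimum $\gamma_*$. The Laplacian $L=\operatorname{diag}(\gamma)-C$ has eigenvalues $0=\lambda_1\le\dots\le\lambda_n$, and a single card has transition matrix $p_t=e^{-tL}$. We write $d^{\rm ind}(t)$ for the total variation distance between $\bigotimes_xp_t(x,\cdot)$ and the uniform law on $[n]^n$. The localizing time $t_n$ is defined by
$$Z(t_n)=1,\qquad Z(t)=n\sum_{i\ge2}e^{-2t\lambda_i}. \tag{1}$$

Our likelihood expansion is stated in the style of Drost, van den Akker and Werker (2009), who treated integer-valued autoregressions near a unit root. They analyze the likelihood ratio directly, discard a remainder, and split the leading term into two parts with different rates. Rare transitions give an approximately sufficient Poisson count, while the many ordinary transitions contribute only a constant.

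Here the rare event is that a card never moves. If $\gamma\equiv1$, there are about $ne^{-t}$ such cards. The other cards each keep a small bias, and together these biases carry information of order $ne^{-2\lambda_2t}$. For $\lambda_2>1/2$ the second part degenerates first, as in the autoregressive model. For $\lambda_2<1/2$ it survives as a Gaussian shift.

The main difficulty is the remainder, since the spectrum of $\Delta$ is unknown. Like Teyssier (2020), we retain the representations of bounded level. Levels up to a small multiple of $n$ are controlled by comparison with free particles, in the spirit of spin-wave theory (see Correggi, Giuliani and Seiringer (2015)). For the higher levels we combine the path comparison of Diaconis and Saloff-Coste (1993) with a bound on the density. That bound comes from revealing trajectories one at a time, a conditioning also used by Morris (2006) and Oliveira (2013).

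We do not treat graphs of subpolynomial degree, such as the hypercube, or graphs with vanishing gap. If a few vertices have exceptionally small degree, we obtain only an upper bound on $d(t)$.

Section 2 contains preliminary estimates and Section 3 the main theorem. Section 4 derives cutoff and the profiles. Standard facts are listed in Appendix A, and the deferred proofs are in Appendix B.

## 2. Preliminaries

Limits are taken as $n\to\infty$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{HS}$ the Hilbert–Schmidt norm. The following assumption is in force throughout.

**Assumption 2.1.** *There are constants $K\ge1$ and $\delta\in(0,1/2]$ such that:*

1. *$\max_x\gamma(x)\le K$ and $\lambda_2\ge1/K$;*
2. *$C=B+E$, with $\max|B(x,y)|\le K/n$ and $\|E\|\le Kn^{-\delta}$.*

Let $J$ be the matrix with all entries $1/n$. For dense graphs take $E=0$. For a $D$-regular graph with rates $1/D$ and nontrivial adjacency eigenvalues $O(Dn^{-\delta})$, take $B=J$.

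The assumption gives $\max c\le2Kn^{-\delta}$, $\lambda_n\le2K$ and $\gamma_*\ge(1-1/n)\lambda_2\ge1/(2K)$. Hence, for large $n$ and $0\le s\le t$,
$$\frac{\log n}{3K}\le t_n\le K\log n,\qquad e^{2s/K}\le \frac{Z(t-s)}{Z(t)}\le e^{4Ks}. \tag{2}$$
Put $u_t=p_t-J$, $D_t=\operatorname{diag}(e^{-t\gamma(x)})$, $r=\lceil1/(2\delta)\rceil$ and $K_1=(r+1)K^r$. The first proposition concerns a single walker.

**Proposition 2.1.**

(a) *If $\Gamma_0,\dots,\Gamma_r$ are doubly substochastic, then every row and column of $\Gamma_0C\Gamma_1\cdots C\Gamma_r$ has Euclidean norm at most $K_1/\sqrt n$.*

(b) *There is $s_0=s_0(K,\delta)$ such that $p_{s_0}(x,y)\ge1/(2n)$ for all $x,y$.*

(c) *If a fixed positive fraction of the vertices have $\gamma(x)\le\gamma_*+O(1/\log n)$, then $ne^{-t_n\gamma_*}=O(1)$.*

The *level* of the irreducible representation of $S_n$ indexed by a partition $\alpha$ is $n-\alpha_1$. For $f\in L^2(U)$, let $f^{(j)}$ be its projection on the matrix entries of the representations of level $j$. Define $f^{\le j}$ and $f^{>j}$ accordingly. These projections commute with $\Delta$.

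**Proposition 2.2.** *Put $v_j=K(j/n+n^{-\delta})$. For all $j$ and $t$,*
$$\|f_t^{(j)}\|_2^2\le\frac{(Z(t)e^{2tv_j})^j}{j!}. \tag{3}$$
*Moreover, there is $\kappa=\kappa(K,\delta)>0$ such that $\Delta\ge\kappa j$ on level $j$, for every $j$.*

Neither bound suffices when $j$ is close to $n$. There we also need the following truncation.

**Proposition 2.3.** *For $(\log n)/(4K)\le t\le2K\log n$ there is a function $g$ with $0\le g\le f_t$ such that, for a constant $c_0>0$ and large $n$,*
$$\|f_t-g\|_1\le\exp(-c_0n\sqrt{\log n}),\qquad\|g\|_\infty\le\exp(o(n\log n)).$$

## 3. The limit experiment: Poisson counts and a Gaussian shift

The next assumption holds for all regular graphs, by Proposition 2.1(c).

**Assumption 3.1.** *$ne^{-t_n\gamma_*}=O(1)$.*

For a time $t$, define
$$w_x=ne^{-t\gamma(x)},\qquad a(x,y)=nu_t(x,y),\qquad b(x,y)=a(x,y)-w_x1\{x=y\},$$
$$\bar w=\frac1n\sum_xw_x,\qquad\beta^2=\frac1n\sum_{x,y}b(x,y)^2,\qquad G(\sigma)=\bar w+\sum_xb(x,\sigma(x)).$$
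The approximating experiment consists of the two laws
$$\mathbb Q_t=\bigotimes_x\operatorname{Poisson}\Big(\frac{1+w_x}n\Big)\otimes N(\beta,1),\qquad\mathbb Q=\bigotimes_x\operatorname{Poisson}\Big(\frac1n\Big)\otimes N(0,1).$$

**Theorem 3.1.** *Let $t=t_n+O(1)$. Then*
$$d(t)\le\tfrac12(e^{Z(t)}-1)^{1/2}+o(1). \tag{4}$$
*If Assumption 3.1 also holds, then*
$$f_t(\sigma)=\prod_xnp_t(x,\sigma(x))+o_U(1), \tag{5}$$
$$\log f_t(\sigma)=\sum_x\log(1+w_x)1\{\sigma(x)=x\}-\bar w+G(\sigma)-\frac{\beta^2}2+o_U(1), \tag{6}$$
*where $o_U(1)$ tends to zero in $U$-probability. In that case the Lévy distance between the law of $f_t$ under $U$ and that of $d\mathbb Q_t/d\mathbb Q$ under $\mathbb Q$ tends to zero, and*
$$d(t)=d^{\rm ind}(t)+o(1)=d_{TV}(\mathbb Q_t,\mathbb Q)+o(1). \tag{7}$$

**Proof.** Write $Z=Z(t)$, which is bounded by (2). We use four lemmas, all proved in Appendix B. The first removes the remainder.

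**Lemma 3.1.** *For each fixed $m\ge0$,*
$$\|f_t-f_t^{\le m}\|_1\le\Big(\sum_{j>m}Z^j/j!\Big)^{1/2}+o(1).$$

Taking $m=0$ gives (4). From now on Assumption 3.1 holds. The second lemma separates the two parts of the kernel.

**Lemma 3.2.** *We have $\max_xw_x=O(1)$ and $\max_{x,y}|b(x,y)|\to0$.*

Since $n^{-1}\sum a(x,y)^2=Z$, this yields
$$Z=\frac1n\sum_xw_x^2+\beta^2+o(1). \tag{8}$$

Put $\xi_x=a(x,\sigma(x))$ and $T_q=\sum_x\xi_x^q$. Let $e_j$ be the $j$th elementary symmetric polynomial in the $\xi_x$, which is a fixed polynomial in $T_1,\dots,T_j$. The product in (5) is
$$F=\prod_x(1+\xi_x)=\sum_je_j.$$
We consider these variables also under the law $U'$ that makes $\sigma(1),\dots,\sigma(n)$ independent and uniform on $[n]$. Under $U'$, $F$ is the likelihood ratio of the independent walkers.

**Lemma 3.3.** *Each joint moment of $T_1,T_2,\dots$ is bounded, and its values under $U$ and $U'$ differ by $o(1)$.*

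**Lemma 3.4.** *For each fixed $j$, $\|f_t^{(j)}-e_j\|_{L^2(U)}\to0$.*

For complex $z$ we have $|1+z\xi|^2\le\exp(2\xi\operatorname{Re}z+|z|^2\xi^2)$. Cauchy's estimate on the circle $|z|=2$ therefore gives
$$\Big|F-\sum_{j\le m}e_j\Big|\le2^{-m}\exp(2|T_1|+2T_2). \tag{9}$$
The exponential is tight under both laws. Lemmas 3.1 and 3.4 now give (5), on letting first $n$ and then $m$ tend to infinity.

Under $U'$, each $T_q$ is a sum of bounded independent variables and has bounded mean and variance. Its exponential moments are therefore bounded, so subsequential limits of $(T_1,\dots,T_m)$ are determined by their moments. By Lemma 3.3 and (9), the Lévy distance between the laws of $F$ under $U$ and $U'$ tends to zero. Since $d(t)=\mathbb E_U(1-f_t)_+$ and $d^{\rm ind}(t)=\mathbb E_{U'}(1-F)_+$, the first equality in (7) follows.

Under either law, $G$ and the number of fixed points are tight. The sum $\sum_xb(x,\sigma(x))^2$ has mean $\beta^2$ and variance at most $2\beta^2\max b^2\to0$, by Lemma A.1(b). Expanding the logarithms in $\log F=\sum_x\log(1+\xi_x)$ thus gives the right-hand side of (6), under either law. Together with (5), this proves (6).

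It remains to find the limit law under $U'$. Put $\beta_x^2=n^{-1}\sum_yb(x,y)^2$, and note that $\sum_yb(x,y)=-w_x$. By Lemma 3.2, the pair
$$\big(\log(1+w_x)1\{\sigma(x)=x\},\ b(x,\sigma(x))+w_x/n\big)$$
has characteristic function
$$1+\frac{(1+w_x)^{i\theta_1}-1}n-\frac{\theta_2^2\beta_x^2}2+o(n^{-1}+\beta_x^2),$$
uniformly in $x$. The product over $x$ is
$$\exp\Big(\frac1n\sum_x\{(1+w_x)^{i\theta_1}-1\}-\frac{\theta_2^2\beta^2}2\Big)+o(1).$$
This identifies the law of $F$ asymptotically with that of $d\mathbb Q_t/d\mathbb Q$, and proves the second equality in (7). □

## 4. Applications

We first deduce cutoff and then evaluate the profile in two settings.

### 4.1. Cutoff

**Corollary 4.1.** *Under Assumption 3.1, $\sup_{t\ge0}|d(t)-d^{\rm ind}(t)|\to0$, and*
$$\lim_{h\to\infty}\liminf_nd(t_n-h)=1,\qquad\lim_{h\to\infty}\limsup_nd(t_n+h)=0.$$

**Proof.** The second limit follows from (2) and (4). For the first, put
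$$H(t)=\sum_x\Big(1-\sum_y\sqrt{p_t(x,y)/n}\Big),$$
so that $d^{\rm ind}(t)\ge1-e^{-H(t)}$. At time $t_n$ the array $a$ is bounded and $Z=1$, so $H(t_n)$ is bounded away from zero.

By Proposition 2.1(b), $p_{s_0}=(J+P')/2$ with $P'$ doubly stochastic. Convexity and data processing for the squared Hellinger distance give $H(t+s_0)\le H(t)/2$. Thus $H(t_n-ks_0)\ge2^kH(t_n)$, and (7) gives the first limit.

Finally, (7) is uniform for $t-t_n$ in bounded sets, because it holds along every bounded sequence. Both distances are monotone in $t$, so the two limits extend this uniformity to all $t$. □

Cutoff itself needs less.

**Corollary 4.2.** *Suppose that, for each $\eta>0$, at least $n^{1-o(1)}$ vertices have $\gamma(x)\le\gamma_*+\eta$. Then $d((1-\varepsilon)t_n)\to1$ and $d((1+\varepsilon)t_n)\to0$ for every $\varepsilon\in(0,1)$.*

**Proof.** The second limit follows from (4) and monotonicity. For the first, by Corollary 4.1 it suffices to treat subsequences on which $ne^{-t_n\gamma_*}\ge1$.

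At $t=(1-\varepsilon)t_n$, the expected number of cards that have never moved is
$$\sum_xe^{-t\gamma(x)}\ge n^{\varepsilon/(6K^2)-K\eta-o(1)},$$
which diverges for small $\eta$. For two cards, the probability that neither has moved is $e^{tc(x,y)}=1+o(1)$ times the product of the individual probabilities. By Chebyshev's inequality the number of fixed points diverges in probability, whereas it is tight under $U$. □

### 4.2. Regular graphs

**Corollary 4.3.** *Let $\gamma\equiv1$. Then*
$$t_n=\max\Big(1,\frac1{2\lambda_2}\Big)\log n+O(1).$$
*For $t=t_n+O(1)$,*
$$d(t)=d_{TV}\big(\operatorname{Poisson}(1+ne^{-t})\otimes N(\tilde\beta,1),\ \operatorname{Poisson}(1)\otimes N(0,1)\big)+o(1),$$
*where $\tilde\beta^2=n\sum_{i\ge2:\lambda_i\le3/4}e^{-2t\lambda_i}$. This sum has a bounded number of terms.*

**Proof.** Every $w_x$ equals $w=ne^{-t}=O(1)$, so the total Poisson count is sufficient for the Poisson coordinates. Also,
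$$\beta^2=ne^{-2t}+n\sum_{i\ge2}(e^{-t\lambda_i}-e^{-t})^2.$$
Since $\|B\|_{HS}\le K$, the $i$th singular value of $C$ is at most $K/\sqrt i+Kn^{-\delta}$. Hence at most $4K^2/\theta^2$ eigenvalues satisfy $|1-\lambda_i|>\theta$, provided $\theta\ge2Kn^{-\delta}$.

Take $\theta=(\log n)^{-2}$. The eigenvalues within $\theta$ of one contribute $O(w^2t^2\theta^2)=o(1)$. The other eigenvalues above $3/4$ contribute $O(ne^{-3t/2}\log^4n)=o(1)$. Only boundedly many remain, and so $\beta^2=\tilde\beta^2+o(1)$.

Now apply (7). The formula for $t_n$ follows from (8), which reads $w^2+\tilde\beta^2\to1$ at $t=t_n$. □

Thus the profile is Poissonian if $\liminf\lambda_2>1/2$, and Gaussian if $\limsup\lambda_2<1/2$. Both parts can occur together. Split the vertices into two equal halves, with rates $3/(2n)$ within halves and $1/(2n)$ between them. The degree is $1+O(1/n)$ and $\lambda_2=1/2$. At $t=\log n+h$, the limiting Poisson mean is $1+e^{-h}$ and the Gaussian shift is $e^{-h/2}$.

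### 4.3. When the fixed points are sufficient

**Corollary 4.4.** *Suppose that Assumption 3.1 holds and $\liminf\lambda_2/\gamma_*>1/2$. Then, for $t=t_n+O(1)$, we have $\beta\to0$ and*
$$\log f_t(\sigma)=\sum_x\log(1+w_x)1\{\sigma(x)=x\}-\bar w+o_U(1).$$

**Proof.** Conditioning on the first jump of a walker gives
$$u_t=D_t(I-J)+\int_0^tD_sCu_{t-s}\,ds. \tag{10}$$
Insert $C=B+E$. For $B$ use $\|B\|_{HS}\le K$. For $E$ use Lemma A.1(a), noting that $\|D_t\|_{HS}$ and $\|u_t\|_{HS}$ are $O(n^{-1/2})$. This gives
$$\beta=\sqrt n\,\|u_t-D_t\|_{HS}=O(t)\big(\sqrt n\,e^{-t\min(\gamma_*,\lambda_2)}+n^{-\delta}\big).$$
The right-hand side tends to zero because $e^{-t\gamma_*}=O(1/n)$. Lemma A.1(b) then gives $G=o_U(1)$, and (6) applies. □

**Example 1 (random graphs).** Let $A$ be the adjacency matrix of $G(n,p)$, with $np\ge n^\eta$ for a fixed $\eta>0$, and put $C=A/(np)$. By the scalar and matrix Bernstein inequalities, with high probability both $\max_x|\gamma(x)-1|$ and $\|C-J\|$ are $O(\sqrt{\log n/(np)})$. Both assumptions then hold, and $\lambda_2\to1$. By (8), $t_n=\log n+o(1)$. Hence, in probability,
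$$d(\log n+h)\to d_{TV}(\operatorname{Poisson}(1+e^{-h}),\operatorname{Poisson}(1)).$$
This is the profile that Teyssier obtained on the complete graph. By Corollary 4.3 it also holds on every non-bipartite Ramanujan graph of polynomial degree.

**Example 2 (biased transpositions).** Let $c(x,y)=q_xq_y/n$, where the weights have mean one and are bounded away from zero and infinity. Then $L=\operatorname{diag}(q)-qq^{\mathsf T}/n$, and interlacing gives $\lambda_2\ge q_*=\min_xq_x$. If $q_x\propto\phi(x/n)$ for a continuous positive $\phi$ on $[0,1]$, Corollary 4.2 gives cutoff.

Suppose instead that a limiting fraction $\pi>0$ of the weights equal $q_*$, and that the others stay bounded away from $q_*$. Corollary 4.4, (7) and (8) give
$$d\Big(\frac{\log n+h}{q_*}\Big)\to d_{TV}\big(\operatorname{Poisson}(\pi(1+e^{-h})),\operatorname{Poisson}(\pi)\big).$$
An asymptotically most powerful test of uniformity therefore counts the fixed points among the cards of smallest weight only.

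## Appendix A: Auxiliaries

Let $\rho_\alpha$ be the real orthogonal irreducible representations of $S_n$, with dimensions $d_\alpha$. Let $\Omega_k\subset[n]^k$ be the set of tuples with distinct entries. The multiplicity $m_\alpha(k)$ of $\rho_\alpha$ in $\ell^2(\Omega_k)$ equals the dimension of the space of vectors in $\rho_\alpha$ fixed by $S_{n-k}$. Let $\Delta^\circ$ denote $\Delta$ for the rates $c\equiv1/n$. The following facts are standard; see Diaconis (1988).

**Proposition A.1.** *Let $\alpha$ have level $j$.*

(a) *We have $m_\alpha(k)>0$ if and only if $j\le k$, and then $d_\alpha\le\binom nkm_\alpha(k)$. For fixed $j$, $d_\alpha=(1+O(1/n))\,m_\alpha(j)\,n^j/j!$.*

(b) *$\Delta^\circ$ acts on $\rho_\alpha$ as a scalar. It is at least $j/2$, and equals $j+O(1/n)$ for fixed $j$.*

(c) *The $\alpha$-component of $f_t$ is $d_\alpha\operatorname{tr}(e^{-t\rho_\alpha(\Delta)}\rho_\alpha(\sigma))$. For any matrix $M$, $\|\operatorname{tr}(M\rho_\alpha(\cdot))\|_2^2=\|M\|_{HS}^2/d_\alpha$.*

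The inequality in (a) holds because the fixed spaces of the $\binom nk$ conjugates of $S_{n-k}$ span an invariant subspace. The asymptotic relation follows from the hook formula. The scalar in (b) is $\{\binom n2-\operatorname{ct}(\alpha)\}/n$, where the content sum $\operatorname{ct}(\alpha)$ is at most $n(\alpha_1-1)/2$.

**Lemma A.1.**

(a) *For self-adjoint $A,A'$ on finite-dimensional spaces and $0\le s\le t$,*
$$\|e^{-sA}Ye^{-(t-s)A'}\|_{HS}\le\|Y\|\max(\|e^{-tA}\|_{HS},\|e^{-tA'}\|_{HS}).$$

(b) *Under $U$ and under $U'$, $\operatorname{Var}\sum_x\phi(x,\sigma(x))\le\sum_{x,y}\phi(x,y)^2/(n-1)$.*

Part (a) is Hölder's inequality for Schatten norms. Part (b) is immediate under $U'$, and under $U$ it follows from the variance formula of Hoeffding (1951).

## Appendix B: Proofs

**Proof of Proposition 2.1.** (a) The matrices $\Gamma_i$ contract $\ell^1$ and $\ell^2$. Also, $\|Cv\|_1\le K\|v\|_1$ and
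$$\|Cv\|_2\le Kn^{-1/2}\|v\|_1+Kn^{-\delta}\|v\|_2.$$
Start from a coordinate vector. By induction, its $\ell^2$ norm after $i$ factors $C$ is at most $K^i(in^{-1/2}+n^{-i\delta})$. Take $i=r$, and transpose for the rows.

(b) Let $R_s(x,y)$ be the probability that a walker from $x$ is at $y$ at time $s$ and has made at least $r$ jumps. Integrating over the first $r$ jump times and using (a), the rows of $R_s$ have norm at most $K_1s^r/\sqrt n$. Their sums are at least $1-\theta_s$, where $\theta_s=\mathbb P\{\operatorname{Poisson}(s/2K)<r\}$. Therefore
$$p_{3s}(x,y)\ge(R_sp_sR_s^{\mathsf T})(x,y)\ge\frac{(1-\theta_s)^2-K_1^2s^{2r}e^{-s/K}}n.$$
Choose $s$ large.

(c) Let $S$ be the given set of vertices, and let $m=|S|$. The vectors supported on $S$ with sum zero form a space of dimension $m-1$. The compression of $L$ to this space has trace at most $\sum_{x\in S}\gamma(x)$. Jensen's inequality and (2) give
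$$1=Z(t_n)\ge n(m-1)\exp\Big(-\frac{2t_n}{m-1}\sum_{x\in S}\gamma(x)\Big)\ge n(m-1)e^{-2t_n\gamma_*-O(1)}.\qquad\square$$

**Proof of Proposition 2.2.** Embed $\ell^2(\Omega_j)$ in $\ell^2([n]^j)$ by extending functions by zero, and let $1_\Omega$ be the projection on it. Let $L_j$ be the sum of $j$ copies of $L$, one acting on each coordinate. For $\psi\in\ell^2(\Omega_j)$, direct comparison of the jumps gives
$$1_\Omega L_j\psi=\Delta\psi+V\psi-X\psi, \tag{11}$$
where
$$V(x)=\sum_{i\ne l}c(x_i,x_l),\qquad X\psi(x)=\sum_{i<l}c(x_i,x_l)\{\psi(x)-\psi(x^{il})\}.$$
Here $x^{il}$ is $x$ with coordinates $i$ and $l$ exchanged. We have $0\le X\le V$ as operators, and Assumption 2.1(2) gives $V\le jv_j$.

Let $\mathcal H_j$ be the level $j$ part of $\ell^2(\Omega_j)$, with projection $\Pi$. Functions on $\Omega_j$ that ignore a coordinate contain only lower levels. Hence every $\psi\in\mathcal H_j$ sums to zero in each coordinate, that is, $\mathcal H_j$ lies in the range of $Q=(I-J)^{\otimes j}$.

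By (11), $\langle\psi,\Delta\psi\rangle\ge\langle\psi,L_j\psi\rangle-jv_j\|\psi\|^2$ on $\mathcal H_j$. The min–max principle gives
$$\operatorname{tr}(e^{-2t\Delta}\Pi)\le e^{2tjv_j}\operatorname{tr}(e^{-2tL_j}Q)=e^{2tjv_j}(Z(t)/n)^j. \tag{12}$$
By Proposition A.1, $\|f_t^{(j)}\|_2^2\le\binom nj\operatorname{tr}(e^{-2t\Delta}\Pi)$. This proves (3).

For the second claim, fix $f\in L^2(U)$ and put $\varrho(x,y)=\|f-f((xy)\,\cdot)\|_2$, with $\varrho(x,x)=0$. The identity $(xz)=(xy)(yz)(xy)$ gives $\varrho(x,z)\le2\varrho(x,y)+\varrho(y,z)$. Along any path, therefore,
$$\varrho(x_0,x_N)^2\le4N\sum_{i=1}^N\varrho(x_{i-1},x_i)^2.$$
Average this over the stationary chain with transition matrix $I-L/K$, run for an independent $\operatorname{Poisson}(Ks_0)$ number $N$ of steps. Proposition 2.1(b) yields
$$\frac1{2n}\sum_{x,y}\varrho(x,y)^2\le\frac{4\mathbb EN^2}K\sum_{x,y}c(x,y)\varrho(x,y)^2.$$
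So $\Delta\ge K\Delta^\circ/(8\mathbb EN^2)$, and Proposition A.1(b) completes the proof. □

**Proof of Proposition 2.3.** Let $N_i$ be the number of swaps during $[0,t]$ between card $i$ and cards with larger labels. Put $k=\lceil n(\log n)^{-1/4}\rceil$. Let $\mathcal A$ be the event that fewer than $k$ cards have $N_i<2r$, and define $g(\sigma)=n!\,\mathbb P(\sigma_t=\sigma,\mathcal A)$.

Condition on the trajectories of cards $1,\dots,i-1$, and call a vertex free when none of them occupies it. These trajectories reveal the Poisson clock of an edge only while that edge meets an occupied vertex. Conditionally, then, card $i$ jumps between free vertices at the rates $c(x,y)$, and $N_i$ counts these jumps. In addition, each move of an earlier card acts as a known bijection between the free sets before and after it. The conditional transition matrices of card $i$, padded with zeros, are thus doubly substochastic.

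Bound $1\{N_i\ge2r\}$ by $\binom{N_i}{2r}$ and integrate over the $2r$ selected jump times. The integrand is an entry of a product $\Gamma_0C\Gamma_1\cdots C\Gamma_{2r}$. Splitting this product in the middle and applying Proposition 2.1(a) to both halves, we get
$$\mathbb P(\sigma_t(i)=y,\ N_i\ge2r\mid\text{earlier trajectories})\le K_1^2t^{2r}/n.$$
The event on the left is determined by the first $i$ trajectories. On $\mathcal A$, some set of $n-k$ cards all have $N_i\ge2r$. Summing over this set and conditioning successively gives
$$\|g\|_\infty\le n!\,2^n(K_1^2t^{2r}/n)^{n-k}=\exp(o(n\log n)).$$

If $\mathcal A$ fails, there is a set $S$ of $k$ cards whose number $M_S$ of mutual swaps is less than $2rk$. Fix $S$. Given the unordered positions of its cards over time, $M_S$ is Poisson with mean $\frac12\int_0^tV\,ds$. Since $(1-e^{-1})/2>1/4$, the Feynman–Kac formula gives
$$\mathbb Ee^{-M_S}\le(e^{-t(\Delta+V/4)}1)(S),$$
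where the operator acts on functions of $k$-sets.

These functions are the symmetric $\psi\in\ell^2(\Omega_k)$, for which $X\psi=0$. As a function of any one coordinate, $\psi$ vanishes at $k-1$ points or more. By the Cauchy–Schwarz inequality, its projection on the constants in that coordinate carries at most a fraction $1-(k-1)/n$ of its squared norm. Thus (11) gives
$$\langle\psi,(\Delta+V)\psi\rangle=\langle\psi,L_k\psi\rangle\ge\lambda_2\frac{k(k-1)}n\|\psi\|^2.$$
Since $\Delta+V/4\ge(\Delta+V)/4$, Markov's inequality and a union bound give
$$\mathbb P(\mathcal A^c)\le\binom nk^{3/2}e^{2rk}\exp\Big(-\frac{tk(k-1)}{4Kn}\Big)\le\exp(-c_0n\sqrt{\log n}).\qquad\square$$

**Proof of Lemma 3.1.** Put
$$\varepsilon=\frac1{40K^2},\qquad s=\varepsilon\log n,\qquad k=\lfloor\varepsilon n\rfloor,\qquad\ell=\lfloor n(\log n)^{-3/4}\rfloor.$$
By (2), for large $n$ we have $Z(\tau)e^{2\tau v_j}\le n^{1/5}$ whenever $j\le k$ and $\tau\in\{t-s,t\}$. Hence (3) gives $\|f_{t-s}^{\le k}\|_2^2\le\exp(n^{1/5})$.

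At time $t$, the factor $e^{2tv_j}$ tends to one uniformly in $j\le\sqrt n$. The levels $\sqrt n<j\le\ell$ contribute at most $\sum_{j>\sqrt n}(en^{1/5}/j)^j=o(1)$. Thus
$$\sum_{m<j\le\ell}\|f_t^{(j)}\|_2^2\le\sum_{j>m}Z^j/j!+o(1).$$
It remains to prove that $\|f_t-f_t^{\le\ell}\|_1\to0$.

Let $g\le f_{t-s}$ be given by Proposition 2.3. For a set $S$ of $k$ cards, let $P_S$ be conditional expectation under $U$ given the position of each card in $S$. The operator $\sum_SP_S$ is central. Taking traces shows that it acts on the $\alpha$-component as the scalar $\binom nkm_\alpha(k)/d_\alpha$, which is at least one on levels up to $k$.

The range of $P_S$ lies in those levels, and $0\le P_Sg\le P_Sf_{t-s}$. Therefore
$$\|g^{\le k}\|_2^2\le\sum_S\|P_Sg\|_2^2\le2^n\|f_{t-s}^{\le k}\|_2^2=e^{O(n)}.$$

Put $\tilde g=e^{-s\Delta}g$. By Proposition 2.2 and $\|g\|_2^2\le\|g\|_\infty$,
$$\|\tilde g^{>\ell}\|_2^2\le e^{-2s\kappa\ell+O(n)}+e^{-2s\kappa k+o(n\log n)}\to0.$$
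Moreover, $\|f_t-\tilde g\|_1\le\exp(-c_0n\sqrt{\log n})$. The projection on levels up to $\ell$ has $L^1\to L^2$ norm $(\sum d_\alpha^2)^{1/2}$, the sum being over those levels. By Proposition A.1(a) this is at most $2n^\ell\le2\exp(n(\log n)^{1/4})$. Consequently
$$\|f_t-f_t^{\le\ell}\|_1\le\|f_t-\tilde g\|_1+\|\tilde g^{>\ell}\|_2+\|(\tilde g-f_t)^{\le\ell}\|_2\to0.\qquad\square$$

**Proof of Lemma 3.2.** The bound on $w_x$ is immediate from Assumption 3.1. Apply (10) $r$ times, and then apply its transpose $r$ times to the remaining factor $u$. This writes $u_t$ as a sum of three kinds of terms.

The first is $D_t(I-J)$, whose entries differ from those of $D_t$ by $O(n^{-2})$.

Next, for each $1\le i<2r$, there is an $i$-fold integral of a product containing $i$ factors $C$, one factor $I-J$, and factors $D$ with total time $t$. Its entries are bounded in absolute value by
$$t^ie^{-t\gamma_*}(K^{i-1}\max c+K^i/n)=o(1/n).$$

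The last term is a $2r$-fold integral of products of the form $(DC)^ru_s(CD)^r$, again with total time $t$. Each $e^{\tau\gamma_*}D_\tau$ is doubly substochastic, and $\|u_s\|=e^{-s\lambda_2}$. By Proposition 2.1(a), the entries of this term are bounded by $t^{2r}K_1^2e^{-t/(2K)}/n=o(1/n)$. □

**Proof of Lemma 3.3.** Expand a product of the $T_q$ and group equal indices. This gives a fixed linear combination of the quantities
$$\sum_{x\in\Omega_k}\mathbb E\prod_{l=1}^k\phi_l(x_l,\sigma(x_l)), \tag{13}$$
where $\phi_l=a^{q_l}$ is an entrywise power. We show that, under both laws, (13) equals $\prod_l\{n^{-1}\sum_{x,y}\phi_l(x,y)\}+o(1)$.

By Lemma 3.2, each $\phi_l$ is bounded, and its absolute row and column sums are uniformly $o(n)$. If $q_l=1$, its row and column sums vanish. If $q_l\ge2$, then $\sum_{x,y}|\phi_l|=O(n)$.

Up to a factor $(1+o(1))n^{-k}$, (13) is the sum of $\prod_l\phi_l(x_l,y_l)$ over $x\in\Omega_k$, and over $y\in\Omega_k$ or $y\in[n]^k$ according to the law. Remove the distinctness constraints by inclusion–exclusion. The resulting unrestricted sums are indexed by bipartite multigraphs with $k$ edges, and they factor over components. The graph with $k$ disjoint edges gives the claimed product, and a single edge contributes $O(n)$. So it suffices to show that a component with $e\ge2$ edges and $v$ vertices contributes $o(n^e)$.

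If $e\ge v$, sum along a spanning tree and bound the other edges by constants. This gives $n\cdot o(n)^{v-1}=o(n^e)$.

Otherwise the component is a tree, and we choose a leaf edge. If its exponent is one, the sum vanishes. If not, that edge contributes $O(n)$ and each other edge contributes $o(n)$. □

**Proof of Lemma 3.4.** We keep the notation of the proof of Proposition 2.2. For an operator $M$ on $\ell^2([n]^j)$, put $\chi_M(\sigma)=\sum_{x\in\Omega_j}M(x,\sigma x)$. Its level $j$ component is $\chi_{\Pi M\Pi}$. Proposition A.1 gives
$$\|\chi_{\Pi M\Pi}\|_2=O(n^{-j/2})\|M\|_{HS},\qquad\Big\|f_t^{(j)}-\frac{n^j}{j!}\chi_{e^{-t\Delta}\Pi}\Big\|_2\to0. \tag{14}$$
From now on take $M=u_t^{\otimes j}=e^{-tL_j}Q$. Then $e_j=(n^j/j!)\chi_M$ and $\|M\|_{HS}^2=(Z/n)^j$.

Consider $Y=1_\Omega L_j-\Delta1_\Omega$. On $\ell^2(\Omega_j)$ it equals $V-X$, which has norm $O(\max c)$. If $\psi$ vanishes on $\Omega_j$, then for $x\in\Omega_j$
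$$Y\psi(x)=-\sum_{i\ne l}c(x_i,x_l)\psi(x^{i\to l}),$$
where $x^{i\to l}$ has $x_i$ replaced by $x_l$. Each summand defines an operator of squared norm at most $\max_z\sum_yc(y,z)^2\le K\max c$. Hence $\|Y\|=O(n^{-\delta/2})$.

Since $\Pi Q=\Pi$, Duhamel's formula reads
$$e^{-t\Delta}\Pi-\Pi M=\int_0^te^{-s\Delta}\Pi\,Y\,e^{-(t-s)L_j}Q\,ds.$$
Lemma A.1(a) and (12) give
$$\|e^{-t\Delta}\Pi-\Pi M\|_{HS}=O(tn^{-\delta/2}n^{-j/2})=o(n^{-j/2}). \tag{15}$$
By (14), $\|f_t^{(j)}-e_j^{(j)}\|_2\to0$.

It remains to show that the other components of $e_j$ are negligible. Apply the bound on $Y$ to the rates $c\equiv1/n$, for which $L_jM=jM$. It gives $\|(\Delta^\circ-j)1_\Omega M\|_{HS}=o(n^{-j/2})$. On the lower levels, $\Delta^\circ\le j-1+o(1)$. Hence
$$\|(1_\Omega-\Pi)M\|_{HS}=o(n^{-j/2}). \tag{16}$$

Put $z_x=n^{-1}\sum_ya(x,y)^2$. Then $\sum_xz_x=Z$, and $\max_xz_x\to0$ by Lemma 3.2. Therefore
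$$n^j\|1_\Omega M\|_{HS}^2=\sum_{x\in\Omega_j}\prod_iz_{x_i}=Z^j+o(1).$$
Together with (15), (16) and Proposition A.1, this gives $\|f_t^{(j)}\|_2^2=Z^j/j!+o(1)$. The same then holds for $\|e_j^{(j)}\|_2^2$.

On the other hand, Lemma 3.3 and independence under $U'$ give
$$\mathbb E_Ue_j^2=\frac1{j!}\sum_{x\in\Omega_j}\prod_iz_{x_i}+o(1)=\frac{Z^j}{j!}+o(1).$$
By orthogonality, $\|e_j-e_j^{(j)}\|_2\to0$. □
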